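# Scannable real morsifications of all plane curve singularities, and a counterexample in three variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every real plane curve singularity has a real morsification that is also totally real for a prescribed projection: the projection has only real critical points on the curve, and the divide is scannable. The construction is a single formula and uses no blow-ups. It gives mutation equivalent quivers for all real forms of a complex topological type. We also show that existence stops at two variables. In three or more variables there are real isolated singularities for which every small real Morse perturbation has a non-real critical point.

## 1. Introduction

Call a holomorphic function *real* if it commutes with complex conjugation. Let $f$ be a real germ at $0\in\mathbb C^d$ with $f(0)=0$ and an isolated critical point of Milnor number $\mu$. A small perturbation of $f$ has $\mu$ critical points near $0$, counted with multiplicity.

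For $d=2$, a *real morsification* of $f$ is a real analytic family $f_t$ with $f_0=f$ such that, for all small $t>0$, these critical points are real and nondegenerate, and those on the zero level are exactly the saddles. The real curve $\{f_t=0\}$ is its *divide*. Such a family is a nodal deformation in the sense of [LS]: by analyticity, the number and nondegeneracy of the singular points of $\{f_t=0\}$ persist for small complex $t\neq0$.

### Known results

A'Campo [AC] and Gusein-Zade [GZ] constructed real morsifications when all branches are real. Leviant and Shustin [LS, Theorem 1] allowed conjugate branches, under a Newton nondegeneracy condition along the non-real tangents in the resolution. They conjectured that no condition is needed.

Portilla Cuadrado [PC, Theorem A] proved this conjecture in August 2026: every reduced real plane curve germ has a real morsification. This is the best previous result. The proof combines a *trace map* with A'Campo's translations and contractions along a resolution.

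### New results

The first theorem strengthens [LS, Theorem 1] and [PC, Theorem A]. Its proof uses neither.

**Theorem A.** *Let $d=2$, and let $x,y$ be any real coordinates with $m=\operatorname{ord}f(0,y)<\infty$. There are an integer $n\ge1$ and a real morsification $f_t$ such that the following hold for all small $t>0$, with $a=2t^{n/2}$.*

1. *For every $x\in[-a,a]$, all $m$ roots of $f_t(x,\cdot)$ near $0$ are real.*
2. *All complex solutions of $f_t=\partial_yf_t=0$ near $0$ are real. Each is either a node in the strip $|x|<a$ with non-vertical branches, or a simple vertical tangency on a line $x=\pm a$ at which the curve opens into the strip.*

Thus the divide is *scannable* with $m$ strands, in the sense of Fomin, Pylyavskyy, Shustin and Thurston [FPST, §11] (see also [CP]). For a real branch, Gusein-Zade's Chebyshev construction has this shape. Theorem A gives it for every real singularity and every projection.

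To a divide $D$, [FPST] attaches a quiver $Q(D)$, taken up to reversal of all arrows. Their Conjecture 5.5 says that two real morsifications have mutation equivalent quivers exactly when the singularities have the same complex topological type. For the morsifications of Theorem A, we prove that the topological type determines the mutation class.

**Theorem B.** *Suppose that the line $x=0$ is not tangent to $\{f=0\}$. The mutation class of the quiver of the divide constructed in Theorem A depends only on the complex topological type of $f$. In particular, any two real plane curve singularities of the same complex topological type have real morsifications with mutation equivalent quivers.*

Casals [Ca] proved the opposite implication for irreducible singularities and malleable divides, which include scannable ones. We do not prove the conjecture for arbitrary morsifications.

Whether all $\mu$ critical points can be made real is an old question in any number of variables (see [Ar]). Call a real germ $f$ with an isolated critical point *obstructed* if the following holds for every small ball $B$ about $0$: each real holomorphic function on $B$ that is uniformly close enough to $f$ has a degenerate or non-real critical point in $B$. I know of no earlier example of an obstructed germ. Put
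$$H=(x^2+y^2+z^2)(2x^2+y^2+z^2)(2x^2+2y^2+z^2).$$

**Theorem C.**

1. *The germ $H+x^7+y^7+z^7$ is obstructed. So is every real germ $H+h+(\text{terms of degree}>N)$, where $h$ is a form of degree $N\ge7$ that is nonzero at the six singular points of $\{H=0\}\subset\mathbb{CP}^2$.*
2. *There is a nonempty open set $\Omega$ of real ternary sextic forms such that every real germ with lowest-degree part in $\Omega$ is obstructed.*
3. *If $f$ is obstructed, so is $f+w^2$, where $w$ is a new variable.*

Hence the statement "every real isolated singularity in $d$ variables has small perturbations with $\mu$ real critical points" is true **if and only if $d\le2$**.

## 2. Proof of Theorem A

We use the idea of the trace map of [PC], which adds a parametrization in $u$ to its conjugate in $v$ on the annulus $uv=t$. The new point is to apply it to all Puiseux roots over a common $x$-axis, and then to count the zeros of the discriminant.

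### 2.1. The family

Write $f=UP$, where $U$ is a real unit and $P$ is a real Weierstrass polynomial of degree $m$ in $y$. By the Newton–Puiseux theorem, for some $n$,
$$P(u^n,y)=\prod_{\varphi\in\Phi}(y-\varphi(u)),$$
where $\Phi\subset u\,\mathbb C\{u\}$ has $m$ distinct elements. The set $\Phi$ is stable under $\varphi(u)\mapsto\varphi(\zeta u)$ for $\zeta^n=1$. It is also stable under conjugation of coefficients, $\varphi\mapsto\bar\varphi$.

Put $k_{\varphi\psi}=\operatorname{ord}(\varphi-\psi)$. Teissier's formula for the intersection number of $P$ and $\partial_yP$ (see [W, Ch. 6]) gives
$$\frac1n\sum_{\varphi\ne\psi}k_{\varphi\psi}=\operatorname{ord}_x\operatorname{disc}_yP=\mu+m-1,\tag{1}$$
where the sum is over ordered pairs.

Let $\mathcal E$ be the space of real polynomials $E=A(y)+xB(y)$ with $\deg A,\deg B<m$. For $E$ in the unit ball of $\mathcal E$ and $\varphi\in\Phi$, put
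$$\varphi_t(u)=\varphi(u)+tE(u^n,\varphi(u)).$$
The term with $E$ serves only to achieve general position. Consider
$$\prod_{\varphi\in\Phi}\bigl(y-\varphi_{uv}(u)-\bar\varphi_{uv}(v)\bigr).\tag{2}$$

Each of the following operations permutes the factors of (2): the substitution $(u,v)\mapsto(\zeta u,\zeta^{-1}v)$, the exchange of $u$ and $v$, and conjugation of coefficients. The invariants of this dihedral group in $\mathbb R\{u,v\}$ are the convergent series in
$$x=u^n+v^n,\qquad t=uv.$$
So (2) equals $P_t(x,y)$ for a monic polynomial $P_t\in\mathbb R\{x,t\}[y]$. Setting $v=0$ shows that $P_0=P$. We define $f_t=UP_t$.

For example, $f=y^2+x^4$ with $n=1$ and $E=0$ gives the figure eight $f_t=y^2+x^2(x^2-4t)$.

Now let $t=r^2$ with $r>0$, and take $u=re^{i\theta}$, $v=\bar u$. Then
$$P_t(a\cos n\theta,y)=\prod_{\varphi\in\Phi}(y-y_\varphi(\theta)),\qquad y_\varphi(\theta)=2\operatorname{Re}\varphi_t(re^{i\theta}).\tag{3}$$
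This proves assertion 1.

### 2.2. The discriminant

Let $\varphi-\psi=cu^k+\cdots$ with $c\ne0$. Since $E(x,y)-E(x,y')$ is divisible by $y-y'$, we have $\varphi_t-\psi_t=(\varphi-\psi)(1+O(t))$. Hence
$$y_\varphi-y_\psi=2r^k\bigl(\operatorname{Re}(ce^{ik\theta})+O(r)\bigr)\tag{4}$$
in the $C^1$ norm in $\theta$, uniformly in $E$. So there is $r_0>0$ such that, for $0<r\le r_0$, each difference $y_\varphi-y_\psi$ has exactly $2k_{\varphi\psi}$ zeros on $\mathbb R/2\pi\mathbb Z$, all simple. We take $r_0$ so small that the numbers $\varphi(u)$ are distinct for $0<|u|\le r_0$.

Let $\Delta_t=\operatorname{disc}_yP_t$. By (1) and (3), the function $\Delta_t(a\cos n\theta)$ has $2n(\mu+m-1)$ zeros on the circle, with multiplicity. The map $\theta\mapsto a\cos n\theta$ takes each value in $[-a,a]$ exactly $2n$ times, with multiplicity. Therefore $\Delta_t$ has $\mu+m-1$ zeros in $[-a,a]$. By (1), **these are all its complex zeros near $0$** when $t$ is small.

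### 2.3. General position

The interval $0\le\theta\le\pi/n$ parametrizes $[-a,a]$. At an endpoint $\theta_0\in\{0,\pi/n\}$, define an involution of $\Phi$ by $\varphi^*(u)=\bar\varphi(e^{-2i\theta_0}u)$. Then
$$\varphi^*(re^{i\theta_0})=\overline{\varphi(re^{i\theta_0})},\qquad y_{\varphi^*}(\theta_0+\omega)=y_\varphi(\theta_0-\omega).\tag{5}$$

**Lemma 1.** *One can choose $E$ so that, for all small $r>0$:*

- (a) *no three of the $y_\varphi$ agree at a point of $(0,\pi/n)$;*
- (b) *at each endpoint, $y_\varphi=y_\psi$ only if $\psi\in\{\varphi,\varphi^*\}$.*

*Proof.* First fix $r\le r_0$. For $0<\theta<\pi/n$ the number $u^n$ is not real, so $E(u^n,\cdot)$ runs through all complex polynomials of degree less than $m$. Its values at the $m$ points $\varphi(u)$ are therefore arbitrary. Thus a triple coincidence at $\theta$ defines an affine subspace of codimension two in $\mathcal E$, depending smoothly on $\theta$. The union of these subspaces has measure zero.

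At an endpoint, let $\psi\notin\{\varphi,\varphi^*\}$. Some real polynomial of degree less than $m$ equals $1$ at $\varphi(u)$ and $\varphi^*(u)$, and $0$ at the other roots. So $y_\varphi=y_\psi$ defines a proper affine hyperplane in $\mathcal E$.

By Fubini's theorem, we can choose $E$ so that the set of $r\in(0,r_0]$ violating (a) or (b) has measure zero. This set is the projection of a bounded semianalytic subset of the $(r,\theta)$-plane. It is therefore a finite union of points and intervals, and hence finite. ∎

Fix such an $E$. By (a) and the simplicity of the zeros in (4), each multiple root of $P_t$ over $(-a,a)$ is a transverse crossing of two real graphs. It contributes $2$ to the order of $\Delta_t$.

By (b), a multiple root over $\pm a$ is double and comes from a pair $\varphi\ne\varphi^*$. The zero of $y_\varphi-y_{\varphi^*}$ at $\theta_0$ is simple, so (5) gives $y_\varphi'(\theta_0)\ne0$. Hence
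$$\omega\mapsto(\pm a\cos n\omega,\;y_\varphi(\theta_0+\omega))$$
is a smooth arc with a simple vertical tangency, opening into the strip. Since the root is only double, no other branch passes through this point. It contributes $1$ to the order of $\Delta_t$.

Together with §2.2, this proves assertion 2. If there are $\nu$ nodes and $b$ vertical tangencies, then
$$2\nu+b=\mu+m-1.\tag{6}$$

### 2.4. The critical points

We finish with the usual count of nodes and regions, as in [AC] and [LS, §1]. Order the roots over $[-a,a]$ as $Y_1(x)\le\dots\le Y_m(x)$. Let $n_i$ be the number of points where $Y_i=Y_{i+1}$, so that $\sum n_i=\nu+b$.

Between two consecutive such points, the graphs of $Y_i$ and $Y_{i+1}$ bound a compact region. The function $f_t$ vanishes on its boundary and nowhere inside, so it has an interior extremum with nonzero value. This gives at least
$$\sum_{i=1}^{m-1}(n_i-1)=\nu+b-m+1$$
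extrema. Adding the $\nu$ nodes and using (6), we obtain at least $\mu$ distinct real critical points. All of them tend to $0$ with $t$.

The total multiplicity is $\mu$. So these points are nondegenerate, and there are no other complex critical points near $0$. The saddles are exactly the nodes. This proves Theorem A. ∎

## 3. Proof of Theorem B

A scannable divide $D$ with $m$ strands has a positive braid word
$$\beta(D)=\beta_{\rm left}\,\beta_{\rm bulk}\,\beta_{\rm right}\,\beta_{\rm bulk}^{\rm rev}.$$
Here $\beta_{\rm bulk}$ lists the nodes from left to right, with a letter $\sigma_i$ for a crossing of strands $i$ and $i+1$, and $\beta_{\rm bulk}^{\rm rev}$ is the reversed word. The words $\beta_{\rm left}$ and $\beta_{\rm right}$ have a letter $\sigma_i$ for each vertical tangency joining strands $i$ and $i+1$ at that end.

Call two positive words *equivalent* if they are related by braid relations and cyclic shifts. We use the following result of [FPST, §§6, 11–13], proved there through plabic fences:

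> If $\beta(D)$ and $\beta(D')$ are equivalent, then $Q(D)$ and $Q(D')$ are mutation equivalent.

**Step 1: wiring diagrams.** A *wiring diagram* is a subset of $S^1\times\mathbb R$ that is, locally over $S^1$, a union of $m$ graphs of $C^1$ functions, any two of which meet transversally. Cut it along a vertical line without crossings, and read each $k$-fold point as the positive half twist on $k$ strands. This gives a positive word, well defined up to equivalence.

A $C^1$-small perturbation replaces each half twist by a reduced word for the same permutation. Such reduced words are related by braid relations. So the equivalence class is constant in $C^1$-continuous families of wiring diagrams.

The graphs of the $y_\varphi$ form a wiring diagram over $\mathbb R/(2\pi/n)\mathbb Z$. Over $(0,\pi/n)$ it is the part of the divide inside the strip, and over $(\pi/n,2\pi/n)$ it is the mirror image of that part. Its crossings at $0$ and $\pi/n$ correspond to the vertical tangencies. Hence its word is $\beta(D)$, up to a cyclic shift.

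By (4), we may move $E$ to $0$ and decrease $r$ through wiring diagrams. So $\beta(D)$ is equivalent to the word of the diagram
$$\{2\operatorname{Re}\varphi(re^{i\theta}):\varphi\in\Phi\},\qquad r\text{ small}.\tag{7}$$
This diagram does not change if $n$ is replaced by a multiple, apart from reparametrizing $r$ and $\theta$.

**Step 2: matching the roots.** Let $f$ and $\tilde f$ have the same topological type, with root sets $\Phi$ and $\tilde\Phi$ for a common $n$. The line $x=0$ is transverse to both curves. So their branches can be matched in a way that preserves characteristic exponents and the maximal contact orders $\kappa_{ij}$ between roots of the $i$-th and $j$-th branches [W, Chs. 4–5].

Choose a root $\varphi_i$ of each branch so that $\operatorname{ord}(\varphi_i-\varphi_j)=\kappa_{ij}$ for all $i\ne j$. This can be done inductively. Take $l<j$ with $\kappa_{lj}$ largest, and choose $\varphi_j$ with contact $\kappa_{lj}$ with $\varphi_l$. The ultrametric inequality gives the other equalities. Maximality of $\kappa_{ij}$ then implies
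$$\operatorname{ord}(\varphi_i(\zeta u)-\varphi_j(u))=\min\{\operatorname{ord}(\varphi_i(\zeta u)-\varphi_i(u)),\ \kappa_{ij}\}.$$
The first entry of this minimum depends only on $\zeta$, $n$ and the characteristic exponents.

Choose roots $\tilde\varphi_i$ in the same way. Then $\varphi_i(\zeta u)\mapsto\tilde\varphi_i(\zeta u)$ defines a bijection $\varphi\mapsto\tilde\varphi$ from $\Phi$ to $\tilde\Phi$. It commutes with $u\mapsto\zeta u$ and preserves every $k_{\varphi\psi}$.

**Step 3: interpolation.** The series $(1-\lambda)\varphi+\lambda\tilde\varphi$ have these same contact orders for all but finitely many $\lambda\in\mathbb C$. Join $0$ to $1$ by a path avoiding the exceptions. Estimate (4) holds uniformly along this path, and it does not require the set of series to be stable under conjugation. So for small $r$, the diagrams (7) of $f$ and $\tilde f$ are joined by a family of wiring diagrams. Their words are equivalent, and Theorem B follows. ∎

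## 4. Proof of Theorem C

Suppose that a sequence of Morse perturbations has only real critical points. Rescaling produces a polynomial $g=H+(\text{lower terms})$. The absence of critical points near the non-real singular lines of $H$ imposes conditions on $g$ at infinity. We show that these conditions cannot be met.

### 4.1. The sextic

Write $H=q_1q_2q_3$, with the factors in the order given. Then
$$q_2-q_1=x^2,\qquad q_3-q_2=y^2,\qquad 2q_1-q_3=z^2.$$
The three smooth conics are pairwise bitangent. The singular points of $\{H=0\}$ are the six **non-real** points
$$(0:1:\pm i),\qquad(1:0:\pm i\sqrt2),\qquad(1:\pm i:0).$$

The identity $4q_1q_2=(q_1+q_2)^2-x^4$ and its two analogues show that these points are tacnodes. At each such point $p$, a local equation is $\beta^2-\alpha^4$ in suitable coordinates. Its Jacobian ideal $J_p=(\beta,\alpha^3)$ contains the equation, and so does not depend on the choice of local equation. At the three pairs of points, $J_p$ is respectively
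$$(q_1+q_2,\,x^3),\qquad(q_2+q_3,\,y^3),\qquad(q_3+2q_1,\,z^3).\tag{8}$$

**Lemma 2.** *A quintic form lying in all six ideals $J_p$ is a linear combination of $H_x,H_y,H_z$. A quartic form lying in all six is zero.*

*Proof.* The space of such quintics is invariant under sign changes of the variables. So it is spanned by elements of the forms $xK$, $yK$, $zK$ and $xyzL$, where
$$K=\sum_{i\le j}K_{ij}q_iq_j,\qquad L=\sum_i L_iq_i.$$
Modulo the three ideals (8), $K$ is congruent respectively to
$$K_{33}q_3^2+\tfrac12(K_{23}-K_{13})q_3x^2,$$
$$K_{11}q_1^2+\tfrac12(K_{13}-K_{12})q_1y^2,$$
$$K_{22}q_2^2+\tfrac14(K_{12}-2K_{23})q_2z^2.$$
In each line the displayed $q_i$ is a unit.

Suppose that one of $xK,yK,zK$ lies in all the ideals. Then $K_{11}=K_{22}=K_{33}=0$, and two of the three relations
$$K_{23}=K_{13},\qquad K_{13}=K_{12},\qquad K_{12}=2K_{23}$$
hold. This leaves at most one dimension in each of the three cases.

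Modulo the first ideal, $xyzL\equiv L_3q_3xyz$, which forces $L_3=0$. Likewise $L_1=L_2=0$. So the space has dimension at most three. It contains the three linearly independent partial derivatives of $H$, and the first claim follows.

If a nonzero quartic $\gamma$ lay in all the ideals, then $x\gamma,y\gamma,z\gamma$ would span this space. Then $\gamma$ would divide $H_x,H_y,H_z$, which is impossible because the singular set is finite. ∎

### 4.2. Polar values

We use polar curves, as in the Lê–Yomdin method. Represent a singular point by a unit vector $p\in\mathbb C^3$. Use the coordinates
$$X=s(p+\eta),\qquad s\in\mathbb C^*,\quad\eta\in p^\perp\cong\mathbb C^2.$$
Fix a small closed ball $\mathcal U$ about $\eta=0$, of radius less than $1$. We require that $0$ is the only critical point of $H(p+\eta)$ in $\mathcal U$, and that no $p+\eta$ with $\eta\in\mathcal U$ is proportional to a real vector.

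Let $F$ be holomorphic. Suppose that, for $s$ in some annulus, $s^{-6}F(s(p+\eta))$ is sufficiently close to $H(p+\eta)$ on $|\eta|\le1$. Then $\eta\mapsto F(s(p+\eta))$ has three critical points in $\mathcal U$, counted with multiplicity, and none on $\partial\mathcal U$. As $s$ varies, they form a branched cover of the annulus, the *polar curve*.

Let $v_i(s)$, $i=1,2,3$, be the values of $F$ at these points. We call them the *polar values*. Let $v_i'(s)$ be the values of $\partial_s[F(s(p+\eta))]$ at the same points. Symmetric polynomials in the $v_i$, or in the $v_i'$, are holomorphic in $s$. Off a discrete set, the critical points are locally holomorphic in $s$, and $v_i'=dv_i/ds$. By the choice of $\mathcal U$,
$$\text{if all critical points of }F\text{ are real, then }v_i'(s)\ne0\text{ for all }i\text{ and }s.\tag{9}$$

**Lemma 3.**

- (a) *The function $\log\max_{|s|=r,\,i}|v_i(s)|$ is convex in $\log r$.*
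- (b) *Let $V$ be holomorphic on a disc of radius $r$ about $s_0$ in the annulus. Let $I$ index the sheets of a union of connected components of the polar curve over this disc. Then, with an absolute constant $C$,*
$$\max_{i\in I}|v_i'(s_0)-V'(s_0)|\le Cr^{-1}\sup_{s,\ i\in I}|v_i(s)-V(s)|.$$
- (c) *Let $h$ be a form of degree $N$ with $h(p)\neq0$. If $F=H+\tau h+o(\tau)$ on $|X|\le3$ as $\tau\to0$, then*
$$v_i(s)=\tau h(p)s^N(1+o(1))$$
*uniformly on each fixed annulus $0<r_1\le|s|\le1$.*

*Proof.* (a) The function $\log\max_i|v_i|$ is continuous with values in $[-\infty,\infty)$ and is subharmonic off a discrete set. So it is subharmonic, and the three circles theorem applies.

(b) For the same reason, the functions
$$S=\sum_{i\in I}|v_i-V|^2,\qquad S_1=\sum_{i\in I}|v_i'-V'|^2$$
are subharmonic. Off the discrete set $\Delta S=4S_1$, so $\Delta S\ge4S_1$ as measures. Integrating against a cutoff function bounds the integral of $S_1$ over the disc of radius $r/2$ by a constant times $\sup S$. The sub-mean inequality for $S_1$ gives the claim.

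(c) At the critical points, $\eta\to0$ and $\nabla_\eta H=O(\tau)$. In the coordinates $\alpha,\beta$ we have $H=\frac12\beta H_\beta+\frac14\alpha H_\alpha$, so $H=o(\tau)$ there. The term $\tau h$ gives the stated value. ∎

### 4.3. Rigidity

**Lemma 4.** *Let $g=H+g_5+\dots+g_1\ne H$, where $g_i$ is a form of degree $i$. Suppose that at all six points the polar values of $g$ are bounded as $s\to\infty$. Then $g_5$ is a nonzero linear combination of $H_x,H_y,H_z$.*

*Proof.* Let $\gamma=g_{6-j}$ be the nonzero lower term of highest degree, so $1\le j\le5$. At a singular point $p$, write
$$\gamma(p+\eta)\equiv c_0+c_1\alpha+c_2\alpha^2\pmod{J_p}.$$
The unfolding $H(p+\eta)+\sum_{i=j}^5\lambda_ig_{6-i}(p+\eta)$ is induced from the versal unfolding [AGV, §8]
$$\beta^2-\alpha^4+b_2\alpha^2+b_1\alpha+b_0\tag{10}$$
by holomorphic functions $b_l(\lambda)$ with $b_l(0)=0$. Differentiating at $\lambda=0$ gives $\partial b_l/\partial\lambda_j(0)=c_l$.

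Put $\lambda_i=t^i$ with $t=1/s$. The unfolding becomes $s^{-6}g(s(p+\eta))$, and
$$b_l=c_lt^j+O(t^{j+1}).$$
By hypothesis, the critical values of (10) are $O(t^6)$.

The largest modulus of a critical value of (10) is a continuous function of $(b_0,b_1,b_2)$. It is homogeneous of weight $4$ when $b_l$ has weight $4-l$. It vanishes only at the origin, because a polynomial in one variable whose critical values are all zero has a single root. Therefore
$$b_0=O(|t|^6),\qquad b_1=O(|t|^{9/2}),\qquad b_2=O(|t|^3).$$
So at all six points $c_0=0$. Moreover $c_1=0$ if $j\le4$, and $c_2=0$ if $j\le2$.

If $j=5$, the linear form $\gamma$ vanishes at six non-collinear points, which is impossible.

If $j=3$ or $4$, then $\gamma\in(\beta,\alpha^2)$. So $\gamma$ vanishes to order at least two along both conics $\beta=\pm\alpha^2$ through $p$. Each conic contains four of the six points, and $8>2\deg\gamma$. By Bézout's theorem all three $q_i$ divide $\gamma$, which is impossible.

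If $j\le2$, then $\gamma$ lies in every $J_p$, and Lemma 2 finishes the proof. ∎

### 4.4. Non-real critical points

**Proposition 5.** *Let $h$ be a real form of degree $N\ge6$ that is nonzero at the six points. There is $\tau_0>0$ with the following property. Suppose that $F$ is real and holomorphic on $|X|<4$, and that*
$$\sup_{|X|<4}|F-H-\tau h|<\tau_0|\tau|\quad\text{for some real }\tau\text{ with }0<|\tau|<\tau_0.\tag{11}$$
*Then $F$ has a degenerate or non-real critical point.*

*Proof.* Otherwise there are nonzero $\tau_k\to0$ and real functions $F_k=H+\tau_kh+o(\tau_k)$ whose critical points are all real and nondegenerate. We pass to subsequences freely.

**Step 1: normalization.** Let $T$ be the real span of $H_x,H_y,H_z$, and let $W$ be a complement of $T$ in the space of real quintic forms. Send $\xi\in\mathbb R^3$ to the $T$-component of the degree five part of $F_k(X+\xi)$. Near $0$, this map is $O(\tau_k)$-close in $C^1$ to the isomorphism $\xi\mapsto\sum\xi_i\partial_iH$. Its value at $0$ is $o(\tau_k)$. So it has a zero $\xi_k=o(\tau_k)$.

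Replace $F_k$ by $F_k(X+\xi_k)-F_k(\xi_k)$. We still have $F_k=H+\tau_kh+o(\tau_k)$ on $|X|\le3$. The homogeneous parts $F_{k,j}$ now satisfy $F_{k,0}=0$ and $F_{k,5}\in W$. Put
$$\varepsilon_k=\max_{1\le j\le5}\|F_{k,j}\|^{1/(6-j)}.$$
Then $\varepsilon_k\to0$. Also $\varepsilon_k>0$, since $0$ is not a degenerate critical point. Along a subsequence,
$$\varepsilon_k^{-6}F_k(\varepsilon_kX)\longrightarrow g=H+g_5+\dots+g_1\tag{12}$$
locally uniformly on $\mathbb C^3$, with $g\ne H$ and $g_5\in W$.

By Lemma 4, the polar values of $g$ are unbounded as $s\to\infty$ at some singular point $p$. Fix this $p$.

**Step 2: an intermediate scale.** By Cauchy's estimates, for $R\ge1$,
$$|s^{-6}F_k(s(p+\eta))-H(p+\eta)|\le C/R+o(1)$$
when $R\varepsilon_k\le|s|\le1$ and $|\eta|\le1$. Fix $R$ large, so that the polar values $v_{k,i}$ of $F_k$ are defined on this annulus. Put $\kappa_k=\tau_kh(p)$ and
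$$M_k(r)=\max_{|s|=r,\,i}|v_{k,i}(s)|,\qquad D_k(r)=\max_{|s|=r,\,i}\left|\frac{v_{k,i}(s)}{\kappa_ks^N}-1\right|.$$

By (12), $\varepsilon_k^{-6}M_k(\varepsilon_kr)$ converges to the corresponding function $M(r)$ for $g$. Since $M$ is unbounded, there are $R<R_1<R_2$ with $0<M(R_1)<M(R_2)$. By Lemma 3(a), there is $e>0$ such that, for all large $k$,
$$M_k(r)/r^e\ \text{ is nondecreasing on }[R_2\varepsilon_k,1].\tag{13}$$

In particular, there is $c>0$ such that $M_k(A\varepsilon_k)\ge c\varepsilon_k^6$ for each fixed $A\ge R_2$ and all large $k$. Since $N\ge6$ and $\kappa_k\to0$, it follows that $D_k(A\varepsilon_k)\to\infty$. On the other hand, Lemma 3(c) gives $D_k\to0$ uniformly on each fixed interval $[r_1,1]$.

Let $\rho_k$ be the largest $r\le1$ with $D_k(r)=\frac12$. We have shown that
$$\rho_k\to0,\qquad\rho_k/\varepsilon_k\to\infty.$$

**Step 3: the limit at this scale.** The functions
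$$V_{k,i}(\sigma)=\frac{v_{k,i}(\rho_k\sigma)}{\kappa_k\rho_k^N}$$
are defined on the annuli $R_2\varepsilon_k/\rho_k\le|\sigma|\le1/\rho_k$, which exhaust $\mathbb C^*$. The choice of $\rho_k$ and (13) give
$$|V_{k,i}/\sigma^N-1|\le\tfrac12\quad(|\sigma|\ge1),\qquad |V_{k,i}|\le\tfrac32|\sigma|^e\quad(|\sigma|\le1).\tag{14}$$

By Montel's theorem, we may assume that the coefficients of $\prod_i(Z-V_{k,i}(\sigma))$ converge locally uniformly on $\mathbb C^*$. By (14), their limits are polynomials in $\sigma$. The roots $V_1,V_2,V_3$ of the limit polynomial are therefore algebraic functions satisfying (14). None of them is constant, and
$$\max_{|\sigma|=1,\,i}|V_i/\sigma^N-1|=\tfrac12.\tag{15}$$

Lemma 3(b) with $V=0$ shows that the $V_{k,i}'$ are locally bounded on $\mathbb C^*$, uniformly in $k$. Near any point outside a finite set, the distinct limit roots are holomorphic and have disjoint graphs. Apply Lemma 3(b) to the sheets converging to each such root. This gives $V_{k,i}'\to V_i'$ there, after suitable labelling.

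The holomorphic functions $\prod_iV_{k,i}'$ have no zeros, by (9). By Vitali's theorem they converge on $\mathbb C^*$ to $\prod_iV_i'$, which is not identically zero. By Hurwitz's theorem this limit has no zeros. Each factor is locally bounded, so each $V_i'$ is locally bounded away from zero on $\mathbb C^*$.

**Step 4: the limit roots are monomials.** Let $V$ be one of the $V_i$, viewed as a meromorphic function on its compact Riemann surface. Consider
$$\Lambda=\frac{\sigma}{V}\frac{dV}{d\sigma}.$$
By Step 3, $\Lambda$ has no zeros over $\mathbb C^*$. At a point over $0$ or $\infty$, its value is $\operatorname{ord}V/\operatorname{ord}\sigma$. By (14), this value is positive over $0$ and equals $N$ over $\infty$.

A meromorphic function without zeros on a compact Riemann surface is constant. So $\Lambda=N$, and $V_i=C_i\sigma^N$ for some constants $C_i$.

Finally, the coefficients of
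$$\prod_i\left(Z-\frac{v_{k,i}(s)}{\kappa_ks^N}\right)$$
are holomorphic on $\rho_k\le|s|\le1$. So they have the same means on the two boundary circles. Letting $k\to\infty$ gives $\prod_i(Z-C_i)=(Z-1)^3$. Thus every $C_i$ equals $1$, which contradicts (15). ∎

### 4.5. End of the proof

For a germ $f$ as in part 1,
$$\lambda^{-6}f(\lambda X)=H+\lambda^{N-6}h+O(\lambda^{N-5}).$$
This function satisfies (11), with $\tau=\lambda^{N-6}$, for all small $\lambda>0$.

For part 2, take $h=x^6+2y^6+3z^6$, which is nonzero at the six points. Let $\Omega$ be the nonempty open set of real sextic forms satisfying (11). If the lowest-degree part of $f$ lies in $\Omega$, then $\lambda^{-6}f(\lambda X)$ again satisfies (11) for all small $\lambda>0$.

In both cases the critical point of $f$ is isolated, provided $\tau_0$ was chosen small enough. Indeed, a curve of critical points through $0$ would lie in $\{f=0\}$ and be tangent to a singular line of $H$. For small $\lambda$, some polar value of $\lambda^{-6}f(\lambda X)$ would then vanish on $|s|=1$, contrary to Lemma 3(c).

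Condition (11) is open. So Proposition 5 applies to $\lambda^{-6}F(\lambda X)$ for every real $F$ close enough to $f$ on $|X|<4\lambda$. Hence $f$ is obstructed. The form $x^7+y^7+z^7$ has real part $1$ at the six representatives listed in §4.1, so it is an admissible choice of $h$. This proves parts 1 and 2.

For part 3, let $F(X,w)$ be real and close to $f(X)+w^2$. The equation $\partial_wF=0$ has a unique small solution $w(X)$, which is holomorphic and real. The function $F(X,w(X))$ is real and close to $f$, so it has a degenerate or non-real critical point $X_0$. Then $(X_0,w(X_0))$ is a critical point of $F$ of the same kind. ∎

## References

- [AC] N. A'Campo, *Le groupe de monodromie du déploiement des singularités isolées de courbes planes I*, Math. Ann. 213 (1975), 1–32.
- [Ar] V. I. Arnold, *Arnold's Problems*, Springer and PHASIS, 2004.
- [AGV] V. I. Arnold, S. M. Gusein-Zade, A. N. Varchenko, *Singularities of Differentiable Maps, Vol. 1*, Birkhäuser, 1985.
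- [Ca] R. Casals, *Monodromy of plane curve singularities and quiver mutation*, arXiv:2608.12484.
- [CP] O. Couture, B. Perron, *Representative braids for links associated to plane immersed curves*, J. Knot Theory Ramifications 9 (2000), 1–30.
- [FPST] S. Fomin, P. Pylyavskyy, E. Shustin, D. Thurston, *Morsifications and mutations*, J. London Math. Soc. 105 (2022); arXiv:1711.10598.
- [GZ] S. M. Gusein-Zade, *Dynkin diagrams for singularities of functions of two variables*, Funct. Anal. Appl. 8 (1974), 295–300.
- [LS] P. Leviant, E. Shustin, *Morsifications of real plane curve singularities*, J. Singul. 18 (2018), 307–328; arXiv:1703.05510.
- [PC] P. Portilla Cuadrado, *Real morsifications via the trace map*, arXiv:2608.07212.
- [W] C. T. C. Wall, *Singular Points of Plane Curves*, Cambridge University Press, 2004.
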